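\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Gnp}{\mathcal G(n,p)}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}

\title{The threshold for local resilience of\\ bounded-degree spanning graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every graph $H$ with $n$ vertices and bounded maximum degree we determine, up to a factor $n^{o(1)}$, the smallest $p$ for which $\Gnp$ still contains $H$ after an adversary deletes a small constant fraction of the edges at each vertex. The answer is an explicit quantity $p^*(H)$, defined through expected numbers of rooted subgraphs. If $H$ has sublinear bandwidth and is bipartite, or satisfies a weaker local condition, then at this density the minimum degree from the bandwidth theorem already suffices. In particular, subgraphs of $\Gnp$ with minimum degree $(1/2+\gamma)np$ contain all bounded-degree spanning trees for $p\ge n^{-1+\eps}$, and the spanning $d$-dimensional grid for $p\ge n^{-1/d+\eps}$.
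\end{abstract}

\section{Introduction}

A central problem of extremal graph theory asks which minimum degree forces a given spanning subgraph. Hajnal and Szemer\'edi \cite{HS} solved it for clique factors, and Koml\'os \cite{Kom} for almost perfect packings with an arbitrary graph. A far more general class of subgraphs is covered by the following theorem of B\"ottcher, Schacht, and Taraz. A graph has \emph{bandwidth} at most $b$ if its vertices can be ordered so that adjacent vertices are at most $b$ places apart.

\begin{theorem}[Bandwidth theorem \cite{BST}]\label{thm:bst}
For all $r,\Delta\ge2$ and $\gamma>0$ there is $\beta>0$ such that, for large $n$, every $n$-vertex graph with minimum degree at least $(1-1/r+\gamma)n$ contains every $r$-colourable $n$-vertex graph with maximum degree at most $\Delta$ and bandwidth at most $\beta n$.
\end{theorem}

\subsection{Minimum degree theorems in random graphs}

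For which $p$ do such theorems hold a.a.s.\footnote{Asymptotically almost surely, that is, with probability $1-o(1)$.} relative to the random graph $\Gnp$? If $p$ is well below $n^{-1/m_2(H)}$, where
$$
m_2(H)=\max\left\{\frac{e(F)-1}{v(F)-2}\colon F\subseteq H,\ v(F)\ge3\right\},
$$
then all copies of $H$ can be destroyed by removing few edges. Above this density, Conlon, Gowers, Samotij, and Schacht \cite{CGSS} transferred Koml\'os' theorem, and Nenadov and \v Skori\'c \cite{NS} showed that copies of a fixed graph $F$ cover all but $O(p^{-m_2(F)})$ vertices. Some leftover can be unavoidable. One can cheaply remove all triangles at $\Omega(p^{-2})$ vertices \cite{BLS,HLS}, and further obstructions of this kind were found in \cite{NS}. That paper ends by asking when the leftover disappears, and by pointing to the edge probability in the sparse blow-up lemma \cite{ABHKP} as the barrier.

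For cycle factors this was settled by Truji\'c \cite{Tru}. The general results still rest on \cite{ABHKP}. Allen, B\"ottcher, Ehrenm\"uller, and Taraz \cite{ABET} transferred Theorem \ref{thm:bst}, and Allen, B\"ottcher, Kohayakawa, and Neve \cite{ABKN} the Sauer--Spencer theorem. Both assume $p\ge C(\log n/n)^{1/\Delta}$ and that $Cp^{-2}$ vertices of $H$ lie in no triangle. For spanning trees \cite{ABET} needs $p\ge C(\log n/n)^{1/3}$, although almost spanning trees need only $p\ge C/n$ \cite{BCS}.

Very recently, Campos and Cheng \cite{CC} proved a container theorem which applies to graphs of linear size. With it, Campos, Morris, Morris, and Riordan \cite{CMMR} showed that $\Gnp$ itself, with no edges deleted, contains all bounded-degree spanning graphs $H$ with $p\ge n^{-1/m_2(H)+\eps}$.

\subsection{Our contribution}

We determine the correct exponent of $p$ for every bounded-degree graph $H$. Isolated vertices are allowed, so questions about leftover vertices are included.

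Suppose that a vertex $x$ of $H$ is to be placed in a given set of $j$ vertices of $\mathcal G(n,q)$. An edge at distance $i$ from $x$ (measured to its nearer end) can then reach about $\min\{n^2q,j(nq)^{i+1}\}$ edges. If some subgraph containing $x$ and this edge has far fewer copies than that, we expect these copies to be easy to destroy.

\begin{definition}
Let $1/n\le q\le1$ and $j\ge1$. A vertex $x$ of a graph $H$ is \emph{$(j,q)$-free} if
\begin{equation}\label{eq:free}
j\,n^{v(F)-1}q^{e(F)}\ \ge\ \min\{n^2q,\ j(nq)^{i+1}\}
\end{equation}
whenever $F\subseteq H$ is connected and contains $x$ and an edge at distance $i$ from $x$ in $H$. If $v(H)=n$, then $p^*(H)$ is the least $q\in[1/n,1]$ such that, for every $j\in[n]$, at least $j$ vertices of $H$ are $(j,q)$-free.
\end{definition}

\begin{theorem}\label{thm:main}
For all $\Delta\ge2$ and $\eps>0$ there is $c>0$ such that the following holds for $\Gamma\sim\Gnp$.
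\begin{enumerate}[(i)]
\item A.a.s.\ every spanning subgraph $G\subseteq\Gamma$ with $\delta(G)\ge(1-c)np$ contains every $n$-vertex graph $H$ with $\Delta(H)\le\Delta$ and $p\ge n^{\eps}p^*(H)$.
\item If $H$ has $n$ vertices and $n^{\eps-1}\le p\le n^{-\eps}p^*(H)$, then a.a.s.\ some spanning subgraph $G\subseteq\Gamma$ with $\delta(G)\ge(1-o(1))np$ does not contain $H$.
\end{enumerate}
\end{theorem}

Our second theorem recovers the minimum degree of Theorem \ref{thm:bst}. Let $\rho(j,q)$ be the least integer $i\ge1$ with $j(nq)^i\ge n$, or $\infty$ if there is none. A $(j,q)$-free vertex is \emph{strongly $(j,q)$-free} if $\rho(j,q)=1$ (that is, $j\ge1/q$), or if the ball of radius $\rho(j,q)$ around it induces a bipartite graph. Define $p^\circ(H)$ as $p^*(H)$, but with strongly free vertices. Then $p^\circ(H)\ge p^*(H)$, with equality for all bipartite $H$.

\begin{theorem}\label{thm:band}
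For all $r,\Delta\ge2$ and $\gamma,\eps>0$ there is $\beta>0$ such that a.a.s.\ every spanning subgraph $G\subseteq\Gamma\sim\Gnp$ with
$$
\delta(G)\ge\left(1-\frac1r+\gamma\right)np
$$
contains every $r$-colourable $n$-vertex graph $H$ with $\Delta(H)\le\Delta$, bandwidth at most $\beta n$, and $p\ge n^\eps p^\circ(H)$.
\end{theorem}

\begin{corollary}\label{cor:main}
Fix $r,\Delta,d\ge2$, $m\ge1$ and $\gamma,\eps>0$, and let $\beta>0$ be small enough. A.a.s.\ every spanning $G\subseteq\Gamma\sim\Gnp$ with $\delta(G)\ge(1-1/r+\gamma)np$ contains
\begin{enumerate}[(a)]
\item every spanning tree with maximum degree at most $\Delta$, if $p\ge n^{-1+\eps}$;
\item the $d$-dimensional grid with side $n^{1/d}\in\mathbb N$, if $p\ge n^{-1/d+\eps}$;
\item the $(r-1)$-th power of a cycle on all but at most $n^\eps p^{-2}$ vertices, if $r\ge3$ and $p\ge n^{-1/(r-1)+\eps}$;
\item if $p\ge n^{-1/m+\eps}$, every $r$-colourable $n$-vertex graph $H$ with $\Delta(H)\le\Delta$, $m_2(H)\le m$ and bandwidth at most $\beta n$, which has either $n^\eps p^{-m}$ isolated vertices or $n^{1-\eps/2}$ vertices whose balls of radius $\lceil4/\eps\rceil$ induce trees.
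\end{enumerate}
\end{corollary}

The exponents in (a)--(c) cannot be improved. Part (c) should be compared with the leftover $\gamma n$ obtained by \v Skori\'c, Steger, and Truji\'c \cite{SST}. Part (d) extends the leftover bound of \cite{NS} from packings to general graphs, with the chromatic number in place of its critical version. We pay for this generality with a factor $n^\eps$, where the earlier results on special graphs lose a constant or a logarithm.

Section \ref{sec:proof} contains the proofs of the embedding statements. In Section \ref{sec:lower} we prove the lower bound and derive Corollary \ref{cor:main}. Section \ref{sec:remarks} lists two open questions.

\medskip\noindent\textbf{Notation.} We identify a graph with its edge set and with the indicator function of its ordered edges. For functions on a finite set, $\langle f,g\rangle$ is the average of $fg$, and $\|f\|_2^2=\langle f,f\rangle$. On a set of ordered pairs, $\|f\|_\square=\max_{A,A'}|\langle f,1_{A\times A'}\rangle|$. A random map $\phi$ is \emph{$s$-spread} if it takes any prescribed values on any $k$ points with probability at most $s^k$. Throughout, $n$ is sufficiently large, $\eps<1$, and
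$$\omega=n^{\eps/10}.$$

\section{Proof of Theorems \ref{thm:main}(i) and \ref{thm:band}}\label{sec:proof}

We begin with three consequences of the definitions.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(a)]
\item A (strongly) $(j,q)$-free vertex is (strongly) $(j',q')$-free whenever $q'\ge q$ and $j'q'\ge jq$.
\item The ball of radius $\rho(j,q)-1$ around a $(j,q)$-free vertex induces a tree.
\item If all vertices of $H$ are $(n,q)$-free, then
\begin{equation}\label{eq:m2}
n^{v(F)}q^{e(F)}\ge n^2q\quad\text{for every subgraph $F$ with at least one edge.}
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Inequality \eqref{eq:free} says that $jq^{e(F)-1}\ge n^{3-v(F)}$ or $q^{e(F)-i-1}\ge n^{i+2-v(F)}$. Here $e(F)\ge i+1$, and the second alternative holds if $e(F)=1$. As $\rho(j',q')\le\rho(j,q)$, this gives (a). For (b), let $\ell=\rho(j,q)-1\ge1$, so that $j(nq)^\ell<n$. An edge of the ball at distance $i$ which is not in a breadth-first tree yields a connected $F$ through the centre with $v(F)=e(F)\le i+\ell+1$. The left side of \eqref{eq:free} is then at most $j(nq)^{i+\ell+1}/n<j(nq)^{i+1}<n^2q$, a contradiction. Part (c) is \eqref{eq:free} for connected $F$, and follows in general by multiplying over components.
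\end{proof}

The outline of our proof follows \cite{CMMR}. We fix a much sparser graph $G_1\subseteq G$ and consider the parts of copies of $H$ which lie outside $G_1$. If $H\not\subseteq G$, the theorem of Campos and Cheng gives a dense graph $C\supseteq G$ and a sparse family of forbidden subgraphs, one of which lies in every copy of $H$ in $C\cup G_1$. We cover the few vertices where this family is concentrated by bounded pieces of $H$ embedded in $G_1$, and then embed the rest in $C$. The notions of heavy vertices and pairs, and the way the pieces are closed under dense extensions, also come from \cite{CMMR}.

Two further ingredients are needed when edges have been deleted. Lemma \ref{lem:conflict} is a blow-up lemma which avoids forbidden configurations. Lemma \ref{lem:root} shows that a $(j,q)$-free vertex can be placed in any set of $j$ vertices, whatever the adversary does.

\subsection{Containers}

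A \emph{cover} of a hypergraph $\cF$ is a family $\cJ$ of non-empty sets such that every edge of $\cF$ contains a member of $\cJ$. Put $w_q(\cJ)=\sum_{J\in\cJ}q^{|J|}$, and let $V_s$ denote a binomial random subset of $V$ with density $s$.

\begin{theorem}[Campos and Cheng \cite{CC}, see {\cite[Theorem 2.1]{CMMR}}]\label{thm:cc}
Let $0<q<\delta<1/2$ and $s\ge2^{12}\delta^{-1}\log(1/\delta)(\log N)^2q$. Let $\cF$ be a hypergraph on a set $V$ of size $N$. If $w_q(\cJ)\ge4\delta qN$ for every cover $\cJ$ of $\cF$, then $V_s$ is independent with probability at most $e^{-\delta sN}$.
\end{theorem}

We use it in the following form. The derivation is the hard-core container argument of Campos and Samotij \cite{CS}.

\begin{lemma}\label{lem:cont}
Let $q,\delta,s,N$ be as above, with $s\le1/2$. For every hypergraph $\cF$ on $V$ there are at most $(N+1)^{6sN/\delta}$ sets $C\subseteq V$ such that every independent set lies in one of them, and each $\cF[C]$ has a cover $\cJ$ with $w_q(\cJ)<4\delta qN$.
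\end{lemma}
\begin{proof}
Let $z(S)$ be the probability that $S\cup V_s$ is independent. Given an independent set $I$, take a maximal $S\subseteq I$ with $z(S)\le(1-\delta/3)^{|S|}$. Since $z(S)\ge(1-s)^N$, we have $|S|\le6sN/\delta$. By maximality, $I$ lies in
$$C=\{v\colon z(S\cup\{v\})\ge(1-\delta/3)z(S)\}.$$
Let $X$ be $V_s$ conditioned on $S\cup V_s$ being independent. Each $v\in C$ lies in $X$ with probability at least $(1-\delta/3)s$. Given any information on the other elements, it does so with some probability $a\le s$. By convexity, the relative entropy of $\mathrm{Ber}(a)$ with respect to $\mathrm{Ber}(s)$ is at most $2(s-a)$. By the chain rule, that of $X\cap C$ with respect to $C_s$ is at most $2\delta sN/3$. As $X\cap C$ is always independent, $C_s$ is independent with probability at least $e^{-2\delta sN/3}$. Now apply Theorem \ref{thm:cc} to $\cF[C]$, viewed as a hypergraph on $V$.
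\end{proof}

\subsection{A blow-up lemma with conflicts}

Let $R$ be a graph on $[k]\times[r]$ in which each \emph{row} $\{i\}\times[r]$ is a clique. An \emph{$(\eta,d,R)$-partition} of a graph is a vertex partition $(V_a)_{a\in V(R)}$ with two properties. First, $(V_a,V_b)$ is $\eta$-regular with density at least $d$ for every $ab\in R$. Second, every vertex of $V_a$ has at least $d|V_b|$ neighbours in $V_b$ whenever $a\ne b$ are in the same row.

\begin{theorem}[Spread blow-up lemma, Nenadov and Pham \cite{NP}]\label{thm:np}
For all $r,\Delta$ and $d,\theta>0$ there are $\eta,\xi>0$ such that the following holds. Let $D$ have an $(\eta,d,K_r)$-partition with parts of size $N$. Let $g\colon H\to K_r$ be a homomorphism with classes of size $N$, where $\Delta(H)\le\Delta$. Suppose at most $\xi N$ vertices $z$ are given sets $I_z\subseteq V_{g(z)}$ with $|I_z|\ge\theta N$. Then there is an $O(1/N)$-spread random embedding of $H$ in $D$ which maps each such $z$ into $I_z$.
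\end{theorem}

A \emph{conflict} is a non-empty matching $\pi$ between $V(H)$ and $V(D)$. Its \emph{weight} is $(\log n/n)^{|\pi|}$. The \emph{load} of a family of conflicts at a vertex of $H$ or $D$ is the total weight of its members which cover that vertex. We view an embedding as a matching too.

\begin{lemma}\label{lem:conflict}
For all $r,\Delta$ and $d,\theta,\sigma>0$ there is $\eta>0$ such that for every $k$ there is $\xi>0$ with the following property. Suppose that
\begin{itemize}
\item $D$ has at most $n$ vertices and an $(\eta,d,R)$-partition whose parts have size at least $n/(2kr)$, with sizes in a row differing by at most $\xi n$;
\item $\Delta(H)\le\Delta$, and $g\colon H\to R$ is a homomorphism with $|g^{-1}(a)|=|V_a|$ for all $a$, which maps all but $\xi n$ edges into rows;
\item $Z\subseteq V(H)$, $|Z|\le\xi n$, and each $z\in Z$ has a set $I_z\subseteq V_{g(z)}$ with $|I_z|\ge\theta|V_{g(z)}|$;
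\item $\Pi_1$ is a family of conflicts of size at most $1/\sigma$ with all loads at most $n^{-\sigma}$, and $\Pi_2$ is a family of conflicts of total weight at most $1/2$.
\end{itemize}
Then some embedding of $H$ in $D$ maps each $z\in Z$ into $I_z$ and contains no member of $\Pi_1\cup\Pi_2$.
\end{lemma}
\begin{proof}
Put $t_0=\lceil2/\sigma\rceil$ and $t=t_0\lceil1/\sigma\rceil$. There are $t$-regular bipartite graphs of girth more than $t$ with any sufficiently large number of vertices on each side, since a random one has this girth with probability bounded away from $0$. For each $a\in V(R)$ take a disjoint union of such graphs of bounded size, with $|V_a|$ \emph{places} on one side and $|V_a|$ \emph{slots} on the other. Call these the places and slots of class $a$, and call the union over all $a$ the template $T$.

Assign the vertices of $g^{-1}(a)$ to the places of class $a$. Those in $Z$ go to distinct, uniformly chosen components, and the others go uniformly to the remaining places. This assignment is $O(1/n)$-spread. Define a graph $H^+$ on the slots by joining all $T$-neighbours of $y$ to all $T$-neighbours of $y'$ for every $yy'\in H$. Then $\Delta(H^+)\le t^2\Delta$, and the classes give a homomorphism $H^+\to R$. Restrict each $T$-neighbour of $z\in Z$ to $I_z$. No slot is restricted twice.

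Choose a set $X$ of $O(\xi n)$ slots containing the restricted slots and the ends of all edges of $H^+$ not mapped into rows, such that the classes in each row have equally many slots outside $X$. Embed the slots of $X$ one by one. The candidates for a slot are the vertices of its part, or of its restriction, which are adjacent to the images of its embedded neighbours. Choose uniformly an unused candidate which retains at least a $d/2$ fraction of the candidates of every unembedded neighbour. By regularity there are always $\Omega(n)$ choices. Then apply Theorem \ref{thm:np} independently to what remains of each row, restricting the neighbours of $X$ to their unused candidates. This gives an embedding $\phi$ of $H^+$ which, conditioned on the assignment, is $O(1/n)$-spread.

The assignment and $\phi$ turn $T$ into a bipartite graph $\Lambda$ between $V(H)$ and $V(D)$. Every perfect matching of $\Lambda$ is an embedding of $H$ which respects the sets $I_z$. Let $P\subseteq V(H)\times V(D)$ be a forest with $|P|$ edges and $u\le|P|$ trees. It has at most $n^ut^{|P|}$ placements in $T$, each of which occurs with probability $O(1/n)^{|P|+u}$. Thus
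\begin{equation}\label{eq:forest}
\Pr[P\subseteq\Lambda]\le(\log n/n)^{|P|}.
\end{equation}
If $|P|$ is bounded and $u'$ of its trees are required to lie in a given component of $T$, we gain a further factor $O(n^{-u'})$. By \eqref{eq:forest}, with probability at least $1/2$ no member of $\Pi_2$ lies in $\Lambda$.

Fix a component of $T$. We bound the expected number of families of $t_0$ edge-disjoint members of $\Pi_1$ which lie in $\Lambda$ and all use an edge of this component. By the girth condition, the union of such a family is a forest. Split the family into groups, connected through shared vertices. If there are $u'$ groups, then at least $u'$ trees lie in the component. By the bound on the loads, the sum of the products of the weights over all families with $u'$ groups is $O(n^{u'-\sigma t_0})$. So the expected number is $O(n^{-2})$.

Hence there is an outcome in which no component has such a family and no member of $\Pi_2$ lies in $\Lambda$. Delete from $\Lambda$ the edges of a maximal edge-disjoint family of members of $\Pi_1$ lying in it. No conflict survives, and every component loses fewer than $t$ edges. Each component is a union of $t$ disjoint perfect matchings, so one of them remains.
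\end{proof}

\subsection{Placing a free vertex}

We need two standard tools. The first is the dense model theorem, and the second is the deletion method \cite{JR}.

\begin{theorem}[\cite{Gow,RTTV}]\label{thm:dense}
Let $\cT$ be a family of $[0,1]$-valued functions on a finite set, and let $0\le f\le\nu$. If $|\langle\nu-1,\tau\rangle|=o(1)$ uniformly over all products $\tau$ of at most $\log n$ members of $\cT$, including the empty one, then there is a $[0,1]$-valued $f^*$ with $|\langle f-f^*,\tau\rangle|=o(1)$ uniformly over $\tau\in\cT$.
\end{theorem}

\begin{lemma}\label{lem:del}
Let $P(\Gamma)=\sum_Ac_A1[A\subseteq\Gamma]$, where $c_A\ge0$ and $|A|\le k$. With probability at least $1-2^{-h}$ one can delete at most $kh$ edges from $\Gamma\sim\Gnp$ to get $\Gamma'$ with $P(\Gamma')\le2\Ex P$.
\end{lemma}
\begin{proof}
If not, the sum of $c_{A_1}\cdots c_{A_h}$ over pairwise disjoint $A_1,\dots,A_h\subseteq\Gamma$ exceeds $(2\Ex P)^h$. Its expectation is at most $(\Ex P)^h$.
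\end{proof}

The next lemma replaces sparse weights by dense ones. Its proof uses the sampling idea of Conlon and Gowers \cite{CG}. Let $\psi$ be uniform on a set of injections from a set $X$ of bounded size into $[n]$. Let $E$ be an oriented graph on $X$, and suppose that $\psi(e)$ is uniform on a set $\Omega_e$ for each $e\in E$. Given edge weights $f_e\colon\Omega_e\to[0,\infty)$ and \emph{vertex weights} $u_y\colon[n]\to[0,1]$, the \emph{count} is
$$
\Ex_\psi\prod_{e\in E}f_e(\psi(e))\prod_{y\in X}u_y(\psi(y)).
$$

\begin{lemma}\label{lem:trans}
Fix $\sigma>0$. Let $E_0\subseteq E$ be such that $\Omega_e=\Omega_0$ for all $e\in E_0$. Let $h\in\mathbb N$ and $0<s_e\le p/2$ satisfy
\begin{enumerate}[(T1)]
\item $h+n+\sum_{e\in E}s_e|\Omega_e|\le n^{-\sigma}p|\Omega_0|$;
\item for $e\in E_0$ and $\emptyset\ne I\subseteq E\setminus\{e\}$, conditioned on any value of $\psi(e)$, the map $\psi$ takes any prescribed values on $V(I)$ with probability at most $n^{-\sigma}\prod_{e'\in I}s_{e'}$.
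\end{enumerate}
With probability $1-O(2^{-h})$ one can delete $O(h)$ edges from $\Gamma\sim\Gnp$ to get a graph $\Gamma'$ with the following property. For every $0\le f\le\Gamma'/p$ on $\Omega_0$ there is $f^*\colon\Omega_0\to[0,1]$ with $\|f-f^*\|_\square=o(1)$ such that, for every $e\in E_0$, all vertex weights, and all weights at most $1+\Gamma'/p$ on the other edges,
\begin{itemize}
\item changing $f_e$ from $f$ to $f^*$ changes the count by $o(1)$;
\item changing $f_e$ from $f^*$ to $1$ changes it by $O_{|X|}(\|1-f^*\|_2)$.
\end{itemize}
\end{lemma}
\begin{proof}
By linearity we may assume that the vertex weights take values in $\{0,1\}$. Fix $e\in E_0$. Choose $\psi,\psi'$ with a common uniform value on $e$, and independently given this value. Let $I$ be the set of $e'\ne e$ for which $\psi'(e')$ is, as an unordered pair, in $\psi(E)$. With $\mu=1+\Gamma/p$, put
$$
P=\prod_{e'\in E}\mu(\psi(e'))\prod_{e'\in I}s_{e'}^{-1}\prod_{e'\notin I\cup\{e\}}\mu(\psi'(e')),
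$$
and let $P_0$ and $P_1$ be the averages of $P1_{I=\emptyset}$ and $P1_{I\ne\emptyset}$ over $\psi,\psi'$. The function $\mu$ is evaluated on distinct pairs, so $\Ex P_0\le4^{|E|}$ and, by (T2), $\Ex P_1=O(n^{-\sigma})$. Apply Lemma \ref{lem:del} to $P_0$ and $P_1$ for each $e\in E_0$, and to the mean of $\mu$ on each $\Omega_{e'}$. Let $\Gamma'$ be the resulting graph, and from now on let $\mu=1+\Gamma'/p$.

Given weights $f_{e'}\le\mu$ for $e'\ne e$ and vertex weights, write the count as $\langle f_e,w\rangle$, where $w(a)$ is the conditional mean of all other factors given $\psi(e)=a$. As $\mu\le1/s_{e'}$, we have $\langle\mu,w^2\rangle\le P_0+P_1=O_{|X|}(1)$. The second assertion follows by Cauchy--Schwarz.

Independently for all $e'\ne e$ and $a\in\Omega_{e'}$, replace $f_{e'}(a)$ by $1/s_{e'}$ with probability $s_{e'}f_{e'}(a)$, and by $0$ otherwise. The corresponding function $\tilde w$ has mean $w$. The terms of $\psi$ and $\psi'$ are uncorrelated if $I=\emptyset$, so $\Ex\langle\mu,(w-\tilde w)^2\rangle\le P_1$. By Markov's inequality there is an outcome with $\langle\mu,|w-\tilde w|\rangle=o(1)$ in which the new weights have total support $O(\sum s_{e'}|\Omega_{e'}|)$. For every $M$ we then have
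\begin{equation}\label{eq:cap}
\langle\mu,|w-\min\{\tilde w,M\}|\rangle\le o(1)+\langle\mu,w^2\rangle/M.
\end{equation}

Let $\cT$ consist of the functions $1_{A\times A'}$ and $\min\{\tilde w,M\}/M$, over all $M\in[n]$, $e\in E_0$, supports of this size, and vertex weights. This family does not depend on $\Gamma$, and (T1) gives $\log|\cT|=O(n^{-\sigma}p|\Omega_0|\log n)$. By Chernoff's inequality, with probability at least $1-2^{-h}$ we have $|\langle\Gamma/p-1,\tau\rangle|\le1/\log n$ for all products $\tau$ of at most $\log n$ members of $\cT$. Take $f^*$ from Theorem \ref{thm:dense}. Since $|f-f^*|\le\mu$, the first assertion follows from \eqref{eq:cap} with $M\to\infty$ slowly.
\end{proof}

We now describe the setting of the main lemma. Fix $K\in\mathbb N$, $\alpha\ge1/2$ and $\gamma,\zeta,\theta>0$. Let $q\ge\omega/n$, $p=\omega^2q$ and $\Gamma\sim\Gnp$. Consider the following data.
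\begin{itemize}
\item An integer $j\le n/\omega$, a connected graph $F$ on at most $K$ vertices which satisfies \eqref{eq:m2}, and a $(j,q)$-free vertex $x$ of $F$. Put $\rho=\rho(j,q)$. Vertices at distance more than $\rho$ from $x$ are \emph{outer}, and $F^\circ$ is the graph induced by those at distance at least $\rho$.
\item A spanning $G\subseteq\Gamma$ with $\delta(G)\ge\alpha np$, and disjoint sets $U,V^*\subseteq[n]$, where $|U|=j$ and every vertex has at least $np/5$ $G$-neighbours in $V^*$.
\item Vertex sets $S,B$ with $|S|\le Kj$ and $|B|\le n/\omega$, and a set $Y$ of at most $qn^2/\omega$ pairs.
\end{itemize}
An embedding of $F$ in $G$ is \emph{clean} if it maps $x$ into $U$, all other vertices outside $S\cup(B\setminus V^*)$, all outer vertices outside $B$, and no two outer vertices to a pair in $Y$.

\begin{lemma}\label{lem:root}
There is $c_0=c_0(K)>0$ such that a.a.s.\ the following holds for all such data.
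\begin{enumerate}[(a)]
\item If $\alpha\ge1-c_0$, then there is a clean embedding.
\item Let $x$ be strongly $(j,q)$-free, and let $D$ be a graph with $\|G/p-D\|_\square=o(1)$. Take at most $K$ pairs $(N_z,A_z)$, where $N_z$ is a set of outer vertices and $\emptyset\ne A_z\subseteq[n]$. Call a map \emph{$\theta$-extendable} if the image of each $N_z$ has at least $\theta|A_z|$ common $D$-neighbours in $A_z$. Suppose that for every $A\subseteq[n]$ with $|A|\ge(\alpha-\gamma)n$, at least $\zeta n^{v(F^\circ)}$ homomorphisms $F^\circ\to D$ are $2\theta$-extendable and map the vertices at distance $\rho$ into $A$. Then there is a clean $\theta$-extendable embedding.
\end{enumerate}
\end{lemma}
\begin{proof}
By Chernoff's inequality we may assume that $\Delta(\Gamma)\le2np$ and, for all vertex sets $X,X'$,
\begin{equation}\label{eq:edges}
e_\Gamma(X,X')=O\big(p|X||X'|+(|X|+|X'|)\log n\big).
\end{equation}

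\emph{Step 1: a forest.} Let $\ell=\rho-1$, which is bounded, and $b=\lceil nq/\log n\rceil$. Note that $jb^\ell=o(n)$. Grow a forest of depth $\ell$ in $G$ from the roots $U$, level by level, giving each vertex $b$ new children in $V^*\setminus S$ whenever this is possible. A vertex at depth $i$ for which this fails has at least $np/6$ neighbours among the $O(jb^{i+1})$ vertices which lie in $S$ or at depth at most $i+1$. By \eqref{eq:edges} there are $o(jb^i)$ such vertices. Hence $(1-o(1))jb^\ell$ vertices are at depth $\ell$.

Call a vertex good if it is at depth $\ell$ or has at least $b/2$ good children. A root which is not good misses at least $(b/2)^\ell$ of its possible descendants at depth $\ell$. So there is a subforest $T$ with $\lceil j/2\rceil$ roots in which every vertex at depth less than $\ell$ has exactly $\lceil b/2\rceil$ children. Let $L$ be its set of vertices at depth $\ell$, and $V^\circ=[n]\setminus V(T)$. Then $|V^\circ|=n-o(n)$ and, by the definition of $\rho$, $|L|q\ge n^{-o(1)}$.

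\emph{Step 2: properties of $\Gamma$.} For now let $T$ be any fixed forest of this shape in $K_n$. By Lemma \ref{lem:basic}(b) the ball of radius $\ell$ around $x$ induces a tree $F_0$. Let $\psi$ be a uniform injection of $V(F)$ which embeds $F_0$ in $T$, preserving depth, and maps $F^\circ$ into $V^\circ$. Every edge outside $F_0$ is either a \emph{cross} edge, with $\Omega_e=L\times V^\circ$, or a \emph{bulk} edge, which lies in $F^\circ$.

Let $N(X)$ be the number of possible restrictions $\psi|_X$. By symmetry they are equally likely. For every set $I$ of cross and bulk edges and every $e\in I$,
\begin{equation}\label{eq:N}
N(V(I))\,q^{|I|}\ge n^{-o(1)}q|\Omega_e|.
\end{equation}
To see this, let $F'$ consist of $I$ and the paths in $F_0$ from $x$ to $V(I)\cap V(F_0)$. Up to a factor $n^{o(1)}$, the left side is the product over the components $F''$ of $F'$ of $n^{v(F'')}q^{e(F'')}$, with an extra factor $j/n$ for the component containing $x$. By \eqref{eq:free} and \eqref{eq:m2} each term is at least $1$, and the term of the component containing $e$ is at least $q|\Omega_e|$.

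Apply Lemma \ref{lem:trans} with $n^\sigma=\sqrt\omega$, $h=\lceil|L|\log^2n\rceil$ and $s_e=\omega q$ in the following settings, omitting any in which $E_0$ is empty.
\begin{enumerate}[(S1)]
\item $E$ consists of all cross and bulk edges, and $E_0$ of the bulk edges.
\item $X$ is the ball of radius $\rho$, and $E=E_0$ consists of the cross edges.
\item If $\rho=1$ and $xyy'$ is a triangle, $E$ is this triangle and $E_0=\{xy,xy'\}$. Here we take $s_{yy'}=\omega q|L|/n$ instead.
\end{enumerate}
Condition (T1) is immediate. Condition (T2) follows from \eqref{eq:N} in (S1) and (S2). In (S3) it follows from $jq^2\ge1$, which is \eqref{eq:free} for the triangle.

Give $\psi$ the mass $\prod_e\Gamma(\psi(e))/p$, where $e$ runs over cross and bulk edges, times its probability. For outer vertices $y\ne y'$, let $P$ be the sum over pairs $a$ of the squared mass of $\{\psi\colon\psi(yy')=a\}$. Summing over the set $I$ of edges of the second copy which are shared with the first gives
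$$
\Ex P=O\Big(\sum_I\frac{p^{-|I|}}{N(V(I)\cup\{y,y'\})}\Big)\le\frac{n^{o(1)}}{qn^2}.
$$
Here we used \eqref{eq:N}, noting that $y,y'\notin V(I)$ if $I$ has no bulk edge. Apply Lemma \ref{lem:del} to each such $P$. After the deletions, Cauchy--Schwarz shows that the maps with $\psi(yy')\in Y$ have mass at most $\sqrt{2|Y|P}=o(1)$.

There are at most $n^{2|L|}$ forests of the given shape. So a.a.s.\ all of the above holds for all $F,x,j$ and $T$, in particular for the forest from Step 1. Remove the $O(h)$ deleted edges from $G$, and let $f$ be the remaining graph divided by $p$. By \eqref{eq:edges}, $f$ has mean at least $\alpha-o(1)$ on each $\Omega_e$. For a function $\Theta$ of $\psi$, let $t(\Theta)=\Ex\,\Theta(\psi)\prod_ef(\psi(e))$. Let $\Theta_0$ be the indicator that $\psi(F^\circ)$ avoids $S\cup B$.

\emph{Step 3: proof of (a).} Using (S1), replace $f$ by $f^*$ and then by $1$ on each bulk edge. Then do the same on the cross edges using (S2). This gives $t(\Theta_0)\ge1-O_K(\sqrt{c_0})-o(1)\ge1/2$. The pairs in $Y$ account for mass $o(1)$, so a clean embedding exists.

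\emph{Step 4: proof of (b).} Let $f^*_1$ and $f^*_2$ be the models of $f$ from (S1) and (S2). Define $t^*(\Theta)$ as $t(\Theta)$, but with $D$ on the bulk edges and $f_2^*$ on the cross edges. We claim that
\begin{equation}\label{eq:compare}
t(\Theta)=t^*(\Theta)+o(1)\quad\text{for every product $\Theta$ of vertex weights.}
\end{equation}
First replace $f$ by $f_1^*$ on all bulk edges. Fix $\eta>0$. The weak regularity lemma \cite{FK} gives a $[0,1]$-valued step function $\bar f$ with $O_\eta(1)$ steps and $\|f_1^*-\bar f\|_\square\le\eta$. We replace $f_1^*$ by $\bar f$ on each edge $yy'$ with both ends at distance $\rho$. Since $x$ is strongly free, such an edge exists only if $\rho=1$. Fixing the images of all other vertices and using $\Delta(\Gamma)\le2np$, we see that the error is at most a constant times
$$
\Ex_{a\in L}\max_{A,A'}\big|\Ex_{v\ne v'}f(a,v)1_A(v)f(a,v')1_{A'}(v')(f_1^*-\bar f)(v,v')\big|.
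$$
Fix maximising sets for each $a$, and treat the two signs separately. Each part is a difference of two triangle counts with the same cross weights, which are at most $f$. By (S3) these can be replaced by $[0,1]$-valued weights, after which the difference is at most $\eta$. So the error is $O(\eta)+o(1)$.

Now fix the images of the outer vertices, and the steps of $\bar f$ which contain the images of the vertices at distance $\rho$. All bulk weights become constants or vertex weights. So by (S2) we can replace $f$ by $f_2^*$ on the cross edges, with total error $o(1)$. At this point all weights are bounded by $1$, and each bulk weight is within $\eta+o(1)$ of $D$ in the cut norm. Replacing them by $D$ one at a time costs $O(\eta)+o(1)$. As $\eta$ was arbitrary, \eqref{eq:compare} follows.

Let $\kappa_z$ be the proportion of $A_z$ which is joined in $D$ to all of $\psi(N_z)$. Every monomial in the $\kappa_z$ is an average of products of vertex weights. Let $\Theta_1$ be a fixed continuous $[0,1]$-valued function of the $\kappa_z$ which is $1$ if all of them are at least $2\theta$, and $0$ if one is at most $\theta$. By the Weierstrass theorem, \eqref{eq:compare} extends to $\Theta_0\Theta_1$. It remains to show that $t^*(\Theta_1)=\Omega(1)$, since $t^*(\Theta_0\Theta_1)\ge t^*(\Theta_1)-o(1)$.

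Given $\psi|_{F^\circ}$, let $u(a)=\prod_yf_2^*(a,\psi(y))$ for $a\in L$, where $y$ runs over all vertices at distance $\rho$. The product of the cross weights is at least the product of $u(\psi(y_0))$ over the vertices $y_0$ at distance $\ell$. Dropping injectivity costs $o(1)$. Jensen's inequality, applied level by level in $T$, shows that the mean of this product is at least $(\Ex_{a\in L}u(a))^K$. Applying it once more,
$$
t^*(\Theta_1)\ge\Big(\Ex_{a\in L}\Ex_{\psi|_{F^\circ}}\,\Theta_1\,u(a)\prod_{e\in F^\circ}D(\psi(e))\Big)^K-o(1).
$$
If $F^\circ$ has no vertices we are done. Otherwise $f_2^*$ has mean at least $\alpha-o(1)$. Thus for at least $\gamma|L|/3$ elements $a$, the set $A=\{v\colon f_2^*(a,v)\ge\gamma/3\}$ has size at least $(\alpha-\gamma)n$. By the hypothesis, the expression in brackets is at least $\zeta(\gamma/3)^{K+1}-o(1)$.
\end{proof}

\subsection{Completing the proof}

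We quote two more results. The second is part of the `Lemma for $G$' in \cite{BST}.

\begin{theorem}[Haxell \cite{Hax}]\label{thm:hax}
Let $\mathcal A_u$, $u\in B$, be families of sets of size at most $K$. Suppose that for every non-empty $B'\subseteq B$ and every set $S$ with $|S|\le2K|B'|$, some member of $\bigcup_{u\in B'}\mathcal A_u$ avoids $S$. Then one can choose pairwise disjoint sets, one from each family.
\end{theorem}

\begin{lemma}[\cite{BST}]\label{lem:G}
For all $r$ and $\gamma>0$ there is $d>0$ such that for every small $\eta>0$ there are $k_0$ and $\xi_0>0$ with the following property. For every $n$-vertex graph $D$ with $\delta(D)\ge(1-1/r+\gamma)n$ there are $k\le k_0$, a graph $R$ on $[k]\times[r]$ whose rows are cliques and with $\delta(R)>(r-1)k$, and integers $m_a\ge(1-\eta)n/(kr)$ which sum to $n$ and differ by at most $1$ within rows. For all integers $n_a$ with sum $n$ and $|n_a-m_a|\le\xi_0n$, the graph $D$ has an $(\eta,d,R)$-partition with $|V_a|=n_a$.
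\end{lemma}

\begin{proof}[Proof of Theorems \ref{thm:main}(i) and \ref{thm:band}]
We refer to the two statements as Cases I and II. In Case I put $r=\Delta+1$ and $\alpha=1-2c$. In Case II put $\alpha=1-1/r+\gamma/2$, and read `free' as `strongly free'. In both cases $\delta(G)\ge(\alpha+\Omega(1))np$. Let
$$
\rho_0=\lceil10/\eps\rceil+3^r,\qquad K=\lceil10\Delta^{\rho_0+1}/\eps\rceil+1,\qquad M=\lceil10K/\eps\rceil,\qquad\sigma=\frac1{2M}.
$$
Let $d=1/2$ in Case I. In Case II take $d$ from Lemma \ref{lem:G} for $\gamma/2$. Put $\theta=(d/2)^\Delta/2$, and choose $\eta$ small in terms of all these constants. In Case I choose $c\ll\eta$. In Case II take $k_0,\xi_0$ from Lemma \ref{lem:G} and choose $\beta\ll\beta'\ll\xi\ll\eta,\xi_0,1/k_0$.

Put $q_i=\omega^{i-10}p$. We may assume $q_0\ge1/n$, as otherwise there is nothing to prove. For every $H$ under consideration and every $j\in[n]$, at least $j$ vertices are $(j,q_0)$-free. In particular \eqref{eq:m2} holds for $q_0$.

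\emph{Step 1: the random graph.} For each $H$, and each graph $G_1$ on $[n]$ with at most $q_4n^2$ edges, let $\cF(H,G_1)$ be the hypergraph on $E(K_n)$ with edges $H'\setminus G_1$, where $H'$ runs over the copies of $H$. Apply Lemma \ref{lem:cont} with $q=q_3$, $\delta=\omega^{-2}/16$ and $s=q_6$. Over all $H$ and $G_1$ this gives $\exp(O(q_8n^2\log n))=\exp(o(pn^2/\omega))$ containers. By Chernoff's inequality, a.a.s.\ every container $C$ has the following properties.
\begin{enumerate}[(P1)]
\item $\|C\cdot(\Gamma/p-1)\|_\square=o(1)$ and $\|\Gamma/p-1\|_\square=o(1)$.
\item If more than $n/(2\omega)$ vertices have degree below $\alpha n$ in $C$, then $\Gamma\cap C$ violates the minimum degree condition of the theorem.
\end{enumerate}
Keep each edge of $\Gamma$ with probability $q_4/p$ to obtain $\Gamma_1\sim\mathcal G(n,q_4)$. A.a.s.\ $\Gamma$ is such that, with conditional probability at least $1/2$, the graph $\Gamma_1$ has at most $q_4n^2$ edges and satisfies Lemma \ref{lem:root}. We use that lemma with $q=q_2$, with $4\Delta K$ in place of $K$, and in Case II with $\gamma/4$ in place of $\gamma$ and a sufficiently small $\zeta$. Fix such a $\Gamma$, and suppose that $G$ and $H$ satisfy the hypotheses but $H\not\subseteq G$.

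\emph{Step 2: a dense model.} By Chernoff's inequality we can choose $\Gamma_1$ as above so that $G_1=G\cap\Gamma_1$ has $\delta(G_1)\ge\alpha nq_4$ and $\|G_1/q_4-G/p\|_\square=o(1)$. Split $[n]$ into two \emph{halves} such that every vertex has at least $nq_4/5$ $G_1$-neighbours in each. As $G$ is independent in $\cF=\cF(H,G_1)$, it lies in a container $C$, and $\cF[C]$ has a cover $\cJ$ with $w_{q_3}(\cJ)\le q_3n^2/(8\omega^2)$. Viewing its members as graphs without isolated vertices, we get
\begin{equation}\label{eq:cover}
\sum_{J\in\cJ}v(J)^2q_2^{e(J)}\le\frac{q_2n^2}{2\omega^2}.
\end{equation}
Call a vertex \emph{heavy} if the sum of $q_2^{e(J)}$ over the $J$ containing it exceeds $q_2n/\omega$. Call a pair of vertices \emph{heavy} if the sum over the $J$ containing both exceeds $1/\omega$. Let $Y$ be the set of heavy pairs. Let $B$ consist of the heavy vertices and those of degree below $\alpha n$ in $C$. By \eqref{eq:cover} and (P2), $|Y|\le q_2n^2/\omega$ and $|B|\le n/\omega$.

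By (P1) and Theorem \ref{thm:dense}, with $\cT$ consisting of $C$ and all $1_{A\times A'}$, some $[0,1]$-valued function is within $o(1)$ of $G/p$ in the cut norm and has mass $o(1)$ outside $C$. Symmetrising, restricting to $C$ and rounding randomly gives a graph $D\subseteq C$ with $\|G/p-D\|_\square=o(1)$. Only $o(n)$ of its vertices have degree below $\alpha n$. Add all edges of $C$ at these vertices, and all edges of $K_n$ at $B$. Now
$$
\delta(D)\ge\alpha n,\qquad D-B\subseteq C,\qquad\|G_1/q_4-D\|_\square=o(1).
$$

\emph{Step 3: assigning $H$ to clusters.} In Case I let $R=K_r$ and let $g$ be an equitable colouring of $H$, which exists by \cite{HS}. The rest of this step concerns Case II. Apply Lemma \ref{lem:G} to $D$.

Call two ordered $r$-cliques of $R$ \emph{close} if they differ in at most one coordinate. For close $Q,Q'$ we have $Q_iQ'_{i'}\in R$ whenever $i\ne i'$. Any two ordered cliques $Q,Q'$ are joined by a walk of at most $3^{r-1}$ steps between close cliques. This holds in every graph of relative minimum degree above $1-1/r$, by induction on $r$, the case $r=1$ being trivial. Indeed, the induction hypothesis in a neighbourhood joins any two cliques with a common coordinate. Take a common neighbour $a$ of $Q_1$ and $Q_1'$, and pass through cliques beginning with $(Q_1,a)$ and $(Q'_1,a)$.

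Fix a proper colouring $\chi\colon V(H)\to[r]$. Cut the bandwidth order into \emph{segments} of length $\lceil K\beta n\rceil$, and group consecutive segments into blocks of about $\beta'n$ vertices. Each block independently picks an ordered clique. With probability $\xi$ it picks a uniform one. Otherwise it picks a row, with probability proportional to the sum of its $m_a$, in a uniform order. Give this clique to all segments of the block, except that the last $3^r$ segments follow a walk to the clique of the next block. If the segment of $y$ has the clique $Q$, put $g(y)=Q_{\chi(y)}$. Then $g$ is a homomorphism. By Chebyshev's inequality there is an outcome in which
\begin{itemize}
\item $\big||g^{-1}(a)|-m_a\big|\le2\xi n$ for all $a$, and all but $2\Delta\xi n$ edges are mapped into rows;
\item for every $r$-clique $Q$ and $a\in Q$ there are $\Omega(n)$ vertices $y$ with $g(y)=a$ and $g(N_H(y))\subseteq Q$. We call these vertices \emph{switches}.
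\end{itemize}
Take an $(\eta,d,R)$-partition of $D$ with $|V_a|=|g^{-1}(a)|$.

\emph{Step 4: covering $B$.} For $x\in V(H)$, let $W_x$ minimise $n^{|W|}q_1^{e(H[W])}$ over all sets $W$ containing the ball of radius $\rho_0$ around $x$. By \eqref{eq:m2} for $q_0$, the graph $H[W_x]$ is connected and $\omega^{e(H[W_x])}\le n^{\Delta^{\rho_0+1}}$. Thus $|W_x|\le K$. Let $Z_x$ be the set of vertices outside $W_x$ with a neighbour in it, and put $N_z=N_H(z)\cap W_x$ for $z\in Z_x$. The vertices of the sets $N_z$ form the \emph{boundary} of $W_x$. They are at distance at least $\rho_0$ from $x$, and so are outer, because $\rho(j,q_2)\le\lceil10/\eps\rceil$ for every $j$. For the same reason, if $x$ is $(j,q_2)$-free in $H$, then it is so in $H[W_x]$.

In Case II the hypothesis of Lemma \ref{lem:root}(b) holds for $F=H[W_x]$ and $A_z=V_{g(z)}$. To see this, let $|A|\ge(1-1/r+\gamma/4)n$. Fewer than $k$ parts have $|A\cap V_a|<\gamma|V_a|/8$, so we can greedily find an $r$-clique of $R$ avoiding them. Take a walk from this clique to the clique of the segment containing $x$. Map the vertices at distance $\rho,\rho+1,\dots,\rho_0-1$ from $x$ along this walk according to $\chi$, and map the more distant vertices of $W_x\cup Z_x$ by $g$. All these vertices lie in the segment of $x$ or an adjacent one, so this is a homomorphism to $R$. Embedding $F^\circ$ greedily with candidate sets, as in Lemma \ref{lem:conflict}, gives $\Omega(n)$ choices for each vertex and leaves each $z$ at least $(d/2)^\Delta|V_{g(z)}|$ candidates.

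Order $V(H)$ so that the $j$-th vertex is $(j,q_0)$-free. Going through this order, greedily choose a set $X$ of vertices at pairwise distance more than $2(K+M)$. By Lemma \ref{lem:basic}(a), for every $j\le n/\omega$ the set $X$ contains $\Omega(\omega j)$ vertices which are $(j,q_2)$-free.

A \emph{gadget} for $u\in B$ is a vertex $x\in X$ together with an embedding $\psi$ of $H[W_x]$ in $G_1$ such that
\begin{itemize}
\item $\psi(x)=u$, and all other vertices of $B$ in the image lie in the half not containing $u$;
\item the image of the boundary contains no vertex of $B$ and no pair of $Y$;
\item in Case II, $\psi$ is $\theta$-extendable.
\end{itemize}
Let $\mathcal A_u$ consist of the sets $\{x\}\cup\psi(W_x\setminus\{x\})$ in the disjoint union of $V(H)$ and $[n]$. Given $B'$ and $S$ as in Theorem \ref{thm:hax}, let $U$ consist of $j=\lceil|B'|/2\rceil$ vertices of $B'$ in one half, and let $V^*$ be the other half. Some $(j,q_2)$-free vertex of $X$ is not in $S$, and Lemma \ref{lem:root} provides a gadget avoiding $S$. Hence we can choose a gadget for each $u\in B$ so that these sets are disjoint.

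Draw an arc $u\to u'$ if the gadget of $u$ uses $u'\in B\setminus\{u\}$. This digraph is bipartite. By Richardson's theorem \cite{Ric} on digraphs without odd cycles, it has an independent set which sends an arc to every other vertex. Keep the gadgets of this set. They are disjoint and cover $B$. Let $W$ and $Z$ be the unions of their sets $W_x$ and $Z_x$, and let $\psi$ be the combined embedding. Note that $|W|+|Z|=O(n/\omega)$.

\emph{Step 5: the remaining partition.} Put $H'=H-W$ and $D'=D-\psi(W)$. In Case I, partition $V(D')$ arbitrarily into parts of sizes $|g^{-1}(a)\setminus W|$. As $c\ll\eta$, this is an $(\eta,d,R)$-partition.

In Case II, remove $\psi(W)$ from the parts, which leaves a $(2\eta,d/2,R)$-partition. The sizes of the classes of $H'$ and $D'$ now differ by $o(n)$. Join $a$ and $a'$ if they extend a common $(r-1)$-clique of $R$. This graph is connected, as one sees by following the first coordinate along the walks from Step 3. Changing $g$ on a suitable switch moves one vertex from class $a$ to class $a'$. So we can make the sizes equal by changing $g$ on an independent set of $o(n)$ switches outside $W\cup Z$.

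In both cases, let $I_z$ for $z\in Z$ be the common $D$-neighbourhood of $\psi(N_z)$ in the part of $D'$ with index $g(z)$. It is at least a $\theta/2$ fraction of that part.

\emph{Step 6: the conflicts.} Consider $J\in\cJ$ and an embedding $\iota$ of $J$ in $H$ which equals $\psi^{-1}$ on the \emph{roots} $V(J)\cap\psi(W)$, maps all other vertices outside $W$, and uses no edge of $H[W]$. It gives the conflict $\{(\iota(v),v)\colon v\text{ is not a root}\}$. All roots are images of boundary vertices, so no root and no pair of roots from the same gadget is heavy.

The total weight of the conflicts given by $J$ is at most a product over its components. A component with $v$ vertices, $e$ edges and $a$ roots has at most $n\Delta^v$ embeddings if $a=0$, and at most $\Delta^v$ otherwise. So its factor is at most $(\Delta\log n)^{2e}n^{\max\{a,1\}-v}$.

If $a\le1$, then by \eqref{eq:m2} this factor is at most
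\begin{equation}\label{eq:oneroot}
(\Delta\log n)^2\,\frac{q_2^e}{nq_2}\le q_2^e.
\end{equation}
If $a\ge2$, we claim that $n^{a-v}\le q_1^e$, so that the factor is again at most $q_2^e$. If all roots belong to one gadget, this follows from the minimality of $W_x$. If they belong to $b\ge2$ gadgets, then $a\le bK$ and, by connectivity, $e\ge bM$. Hence $n^{a-v}\le\omega^en^{-v}\le q_1^e$.

Let $\Pi_2$ consist of the conflicts from graphs $J$ with $e(J)>M$. Their total weight is at most $\omega^{-M}w_{q_3}(\cJ)=o(1)$. The other conflicts form a family $\Pi_1$ and have size at most $2M$. For these, no component meets two gadgets.

Consider the load of $\Pi_1$ at $y\in V(H')$, according to the component whose image contains $y$. If it has no root, then requiring it to contain $y$ gains a factor $O(1/n)$, and we use \eqref{eq:oneroot} and \eqref{eq:cover}. If it has one root, there are $O(1)$ choices for the root, which is not heavy, and we use \eqref{eq:oneroot}. If it has more, there are $O(1)$ choices for a pair of roots, which is not heavy. Altogether the load at $y$ is at most $n^{o(1)}/\omega$.

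Let $P$ be the set of the $O(n/\omega)$ vertices of $H'$ within distance $M$ of $W$. A vertex $v\in V(D')$ is not heavy, so by \eqref{eq:oneroot} the conflicts which match it to a vertex outside $P$ have total weight at most $n^{o(1)}/\omega$. For every pair $(y,v)$ with $y\in P$ which lies in members of $\Pi_1$ of total weight more than $\log n/n$, replace all these members by the conflict $\{(y,v)\}$. An embedding which avoids the new family avoids the old one. The loads in $H'$ at most double, and the conflicts matching a given $v$ into $P$ now have weight at most $|P|\log n/n$. So all loads are at most $n^{o(1)}/\omega\le n^{-\sigma}$.

Lemma \ref{lem:conflict} now embeds $H'$ in $D'$, respecting the sets $I_z$ and avoiding all conflicts. Together with $\psi$ this gives a copy $H^*$ of $H$. The edges of $H[W]$ are mapped to $G_1$, and all others to $D-B\subseteq C$. Thus $H^*\setminus G_1$ is an edge of $\cF[C]$, and so contains some $J\in\cJ$. But then our embedding contains a conflict given by $J$, a contradiction.
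\end{proof}

\section{A lower bound on the edge probability}\label{sec:lower}

As in \cite{BLS,HLS,NS}, we fix a set of vertices and destroy the copies of certain small graphs which touch it. The main point is to find the right edge to delete from each copy.

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $q=n^{\eps/2}p<p^*(H)$. For some $j\in[n]$, fewer than $j$ vertices are $(j,q)$-free. Fix a set $U$ of $j$ vertices of $\Gamma$. Every copy of $H$ places in $U$ a vertex $x$ for which some $F$ violates \eqref{eq:free}. If such an $F$ has more than $8/\eps$ edges, then $n^{v(F)}p^{e(F)}\le n^{3-\eps e(F)/2}=o(1)$, and we can take $G=\Gamma$.

Otherwise there are boundedly many rooted graphs $(F,x)$ to consider. It suffices, for each of them, to destroy all copies with $x$ in $U$ by deleting $o(np)$ edges at every vertex. Let $e$ be the edge in the violated inequality, and let $i$ be its distance from $x$ in $F$. This is at least its distance in $H$, so \eqref{eq:free} fails for this $i$ too. In particular $F$ is not a path with $i+1$ edges, so $e(F)\ge i+2$.

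Put $n_x=j$ and $n_y=n$ for $y\ne x$. For $F'\subseteq F$ let $\mu(F')=p^{e(F')}\prod_{y\in V(F')}n_y$. Then
\begin{equation}\label{eq:deficit}
\mu(F)\le n^{-\eps/2}\min\{n^2p,j(np)^{i+1}\}.
\end{equation}
For a vertex or edge $a$ of $F$, let $\lambda(a)$ be the minimum of $\mu(F')$ over the subgraphs containing $a$. Put $\tau=n^{\eps/(4v(F))}$. We may assume that $\mu(F')\ge1/\tau$ for all $F'$, since otherwise there is a.a.s.\ nothing to destroy. We claim that some edge $yz$ of $F$ satisfies
\begin{equation}\label{eq:cheap}
\lambda(yz)<\frac{np}{\tau}\min\{\lambda(y),\lambda(z)\}.
\end{equation}

Suppose not, and note that $np/\tau>1$. Some end $y_0$ of $e$ has $\lambda(y_0)\le\lambda(e)\tau/(np)$. Given $y_s$, take a subgraph attaining $\lambda(y_s)$. If it has an edge $y_sy_{s+1}$, then $\lambda(y_sy_{s+1})\le\lambda(y_s)$, and therefore $\lambda(y_{s+1})\le\lambda(y_s)\tau/(np)$. The values decrease, so for some $s<v(F)$ the vertex $y_s$ is isolated in its subgraph. Then $\lambda(y_s)\ge n_{y_s}/\tau$, and
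$$
\mu(F)\ge\lambda(e)\ge\tau^{-v(F)-1}n_{y_s}(np)^{s+1}.
$$
Either $n_{y_s}=n$, or $y_s=x$ and $s\ge i$. Both contradict \eqref{eq:deficit}, which proves the claim.

Let $F'$ attain $\lambda(yz)$. Delete the image of $yz$ from every copy of $F'$ in $\Gamma$, where $x$ is required to lie in $U$ if $x\in V(F')$. This destroys all the copies of $F$ in question. Let $N$ be the number of these copies of $F'$ which map $y$ to a given vertex. Given a bounded number of such copies, the expected number of further ones which meet their union in $F''$ is $O(\mu(F')/\mu(F''))=O(\lambda(yz)/\lambda(y))$. By \eqref{eq:cheap}, $\Ex N^k=O((np/\tau)^k)$ for every fixed $k$. Taking $k$ large, a.a.s.\ $N\le np/\sqrt\tau$ for all vertices. The same holds for $z$, so we have deleted $o(np)$ edges at every vertex.
\end{proof}

We finish by evaluating the parameters in the examples from the introduction. We use throughout that \eqref{eq:free} holds whenever $F$ is a tree.

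\begin{proof}[Proof of Corollary \ref{cor:main}]
By Theorem \ref{thm:band} it suffices to show that $p^\circ(H)\le q$ for some $q\le pn^{-\Omega(1)}$.

(a) Here $p^\circ(H)=1/n$, and bounded-degree trees have bandwidth $o(n)$ \cite{BPTW}.

(b) The grid is bipartite and has bandwidth $O(n^{1-1/d})$. Let $q=n^{-1/d}$. If a connected subgraph $F$ contains two vertices at distance $i+1$, then its $d$ projections along the coordinate directions have at least $d+(d-1)(i+1)$ points in total. Hence $e(F)\le d(v(F)-1)-(d-1)(i+1)$, which gives $n^{v(F)-1}q^{e(F)}\ge(nq)^{i+1}$.

(c) Let $k=r-1$ and $q=pn^{-\eps/3}$. Let $n'$ be the largest multiple of $r$ with $n-n'\ge q^{-2}$, and let $H$ be the $k$-th power of $C_{n'}$ together with isolated vertices. We check that all vertices are $(j,q)$-free for $j\ge q^{-2}$, in which case $\rho(j,q)=1$. A subgraph with $3\le v<n'/k$ vertices is $k$-degenerate, so it has $e\le3+k(v-3)$ edges and $jn^{v-1}q^e\ge jn^2q^3\ge n^2q$. For larger subgraphs, $e\le kv$ and $nq^k\ge n^\eps$ suffice.

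(d) Suppose first that $H$ has $n^\eps p^{-m}=q^{-m}$ isolated vertices, where $q=pn^{-\eps/m}$. For $j\ge q^{-m}$ we have $\rho(j,q)=1$, and every $F$ with $v\ge3$ vertices satisfies
$$jn^{v-1}q^{e(F)}\ge n^2q\cdot jq^m(nq^m)^{v-3}\ge n^2q.$$
In the other case let $q=n^{-1/m+\eps/2}$. All vertices are strongly $(n,n^{-1/m})$-free, and so strongly $(n^{1-\eps/2},q)$-free by Lemma \ref{lem:basic}(a). A vertex whose ball of radius $\lceil4/\eps\rceil$ induces a tree is strongly $(1,q)$-free. Indeed, $\rho(1,q)\le\lceil2/\eps\rceil$, and a connected $F$ containing this vertex and a cycle has at least $4/\eps$ edges, so $n^{v(F)-1}q^{e(F)}\ge n^2$.
\end{proof}

The local obstructions can change the exponent even for bipartite graphs. If $H$ is the $2\times(n/2)$ grid, then $m_2(H)=3/2$. However, every vertex lies in a $4$-cycle, which violates \eqref{eq:free} for $j=1$ and $q<n^{-1/2}$. With the calculation in (b), this gives $p^*(H)=n^{-1/2}$.

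\section{Concluding remarks}\label{sec:remarks}

Theorem \ref{thm:main} finds, for every bounded-degree spanning graph, the exponent of $p$ at which local resilience becomes positive. We obtained the minimum degree of the bandwidth theorem only from $p^\circ(H)$ onwards. The difference comes from Step 4 of Lemma \ref{lem:root}. When $\rho\ge2$, we could not control several edges among the vertices at distance $\rho$, because the adversary has more freedom in choosing these edges than there is randomness in the cross edges.

\begin{question}
Does Theorem \ref{thm:band} hold with $p^*(H)$ in place of $p^\circ(H)$?
\end{question}

The factor $n^\eps$ is what keeps the gadgets and the template bounded, and it is the reason why $c$ depends on $\eps$.

\begin{question}
Does Theorem \ref{thm:main}(i) hold for $p\ge(\log n)^{C}p^*(H)$, with $c$ and $C$ depending only on $\Delta$?
\end{question}

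\end{document}
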